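\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsthm, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rado's Theorem for rough boundaries]{Rado's Theorem and Allard's Boundary Theorem for rough boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the uniqueness in Rado's Theorem survives every small
continuous perturbation of the boundary which is almost straight at
all small scales. The new boundary may spiral and need not be
rectifiable. It bounds exactly one minimal surface, with no
restriction on the genus, orientability, area or singularities of the
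competitors. In particular, in every dimension and codimension, a
$K$-quasisphere with $K$ close to one bounds a unique minimal variety,
which is an embedded ball. For the proof we extend Allard's boundary
regularity theorem from $C^{1,\alpha}$ boundaries to all closed sets
with small Jones $\beta$-numbers.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The basic uniqueness result for the Plateau Problem is Rado's Theorem
\cite{Ra}: a Jordan curve in $\R^3$ which projects one-to-one onto a
convex plane curve bounds a single minimal surface, and that surface
is a graph. For competitors of higher genus see Meeks \cite{Me}. The
other classical criterion is due to Nitsche \cite{Ni}, who showed that
an analytic curve of total curvature at most $4\pi$ bounds a single
minimal disk; see also \cite{EWW}. Both hypotheses can be destroyed by
a perturbation which is arbitrarily small in $C^1$.

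Dean and Tinaglia \cite{DT} asked what remains of Rado's Theorem when
the boundary is only almost graphical. They considered curves on a
sphere which lie in a thin slab and do not double back at one given
scale $h$. They proved that an embedded minimal surface of genus $g$
with such a boundary is graphical outside a collar of width
$(64g+30)h$. Their result gives no bound on the genus, no uniqueness,
and no information inside the collar.

We will show that if the boundary is almost straight at \emph{every}
small scale, then uniqueness holds and the topology is determined, in
all dimensions and codimensions. Fix $2\le m<n$. We write $B_r(x)$ for
open balls in $\R^n$, $B_r=B_r(0)$, and $T_r(S)$ for the closed
$r$-neighborhood of a set $S$. For $x\in\Gamma\subset\R^n$, the Jones
number \cite{Jo} is
$$\beta_\Gamma(x,r)=\min_L\ \sup_{y\in\Gamma\cap B_r(x)}\frac{\dist(y,L)}{r},$$
where $L$ ranges over the $(m-1)$-planes through $x$. We call $\Gamma$
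\emph{$(\eps,r_0)$-straight} if $\beta_\Gamma(x,r)\le\eps$ for all
$x\in\Gamma$ and $r\le r_0$. For suitable $r_0$ this includes compact
$C^1$ submanifolds, Lipschitz graphs of small slope, slow logarithmic
spirals, and snowflakes with small angles, whose Hausdorff dimension
exceeds $m-1$.

The surface $\Sigma_0$ that we perturb will be one of the following.
\begin{itemize}
\item[(A)] $n=m+1$, and $\Sigma_0$ is a minimal graph, smooth up to
the boundary, over the closure of a smooth bounded convex domain in
$\R^m$. No restriction is placed on its slope.
\item[(B)] $n$ is arbitrary, and $\Sigma_0$ is the closure of a smooth
bounded domain in $\R^m\subset\R^n$, with $\R^m\setminus\Sigma_0$
connected.
\end{itemize}
Put $\Gamma_0=\partial\Sigma_0$. Our main result is the following.

\begin{theorem}\label{main}
There is an $\eps=\eps(m,n)>0$ such that, for every $\Sigma_0$ as in
{\rm(A)} or {\rm(B)} and all $r_0,h>0$, there is a $\delta>0$ with the
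following property. Let $\gamma:\Gamma_0\to\R^n$ be continuous with
$|\gamma(x)-x|\le\delta$, and suppose that $\Gamma=\gamma(\Gamma_0)$
is $(\eps,r_0)$-straight. Then there is a smooth embedded minimal
submanifold $\Sigma\subset\R^n\setminus\Gamma$ such that:
\begin{enumerate}
\item $\overline\Sigma=\Sigma\cup\Gamma$, and the pair
$(\overline\Sigma,\Gamma)$ is homeomorphic to $(\Sigma_0,\Gamma_0)$.
\item $\Sigma\setminus T_h(\Gamma)$ lies in a normal graph over
$\Sigma_0$ of $C^1$ norm at most $h$.
\item Every $m$-varifold which is stationary in $\R^n\setminus\Gamma$
and has bounded support is a constant multiple of $\Sigma$.
\end{enumerate}
If $m=2$, every compact connected branched minimal surface whose
boundary is mapped homeomorphically onto $\Gamma$ is an embedding onto
the disk $\overline\Sigma$.
\end{theorem}

The varifolds in (3) need not be rectifiable or have finite mass, and
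they satisfy no boundary condition along $\Gamma$.

\begin{corollary}\label{quasi}
There is a $K_0=K_0(m,n)>1$ such that, if $\Phi:\R^n\to\R^n$ is
$K_0$-quasiconformal, then $\Phi(S^{m-1})$ bounds exactly one minimal
variety in the sense of Theorem~\ref{main}(3). It is a topological
closed $m$-ball whose interior is smoothly embedded.
\end{corollary}

For the asymptotic Plateau Problem in $\mathbb H^3$, a related
uniqueness statement for quasicircles follows from the curvature
estimates of Seppi \cite{Se}.

The obstacle to Theorem~\ref{main} is the behavior of a minimal
surface near a rough boundary. Allard \cite{Al2} proved that a
stationary varifold with $C^{1,1}$ boundary is regular at boundary
points where its mass ratio is close to $1/2$, and Bourni \cite{Bo}
extended this to $C^{1,\alpha}$ boundaries. See \cite{DS} for almost
minimizing currents, \cite{DR} for anisotropic graphs and \cite{DL}
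for a survey. The proofs of Allard and Bourni rest on a boundary
monotonicity formula, whose error terms need not be summable even for
$C^1$ boundaries. We show that the theorem holds without it.

\begin{theorem}\label{allard}
For every $\eta>0$ there is an $\eps=\eps(m,n,\eta)>0$ with the
following property. Let $\Gamma$ be relatively closed in $B_1$, with
$\beta_\Gamma(x,r)\le\eps$ whenever $x\in\Gamma$ and
$B_r(x)\subset B_1$. Let $V$ be a stationary integral $m$-varifold in
$B_1\setminus\Gamma$, with support $\Sigma$. Suppose that
$$0\in\Gamma\cap\overline\Sigma,\qquad
\|V\|(B_1\setminus\Gamma)\le\left(\tfrac12+\eps\right)\omega_m,$$
where $\omega_m$ is the volume of the unit $m$-ball. Then, in
$B_{1/16}$, the set $\Sigma$ is a smooth embedded submanifold, $V$ has
multiplicity one, $|A_\Sigma|\le\eta/\dist(\cdot,\Gamma)$, and
$\Sigma\cup\Gamma$ is a topological $m$-manifold with boundary
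$\Gamma$.
\end{theorem}

No topological assumption is made on $\Gamma$; that it is a manifold
is part of the conclusion. As far as we know, Theorem~\ref{allard} is
new even for $C^1$ boundaries. The constants in these results come
from compactness arguments and are not explicit.

The proofs use the maximum principle in place of boundary
monotonicity. We recover mass bounds at each scale from White's area
blow-up theorem \cite{Wh}, which he used to weaken the mass hypothesis
in Allard's theorems for smooth boundaries. We then improve flatness
in the manner of De Giorgi, measuring it by Hausdorff distance as in
\cite{Sa}. The half-plane which approximates $\Sigma$ may turn
infinitely often about $\Gamma$ as the scale decreases, so uniqueness
cannot be proved by sliding in a fixed direction. Instead, we shrink a
neighborhood of $\Sigma$ whose thickness near $\Gamma$ is proportional
to $\dist(\cdot,\Gamma)^{1/2}$. We treat surfaces of multiplicity one
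first, and arbitrary competitors afterwards.

\section{Barriers}\label{barriers}

For a symmetric matrix $Q$, let $\tr_mQ$ be the sum of its $m$
smallest eigenvalues. This is the minimum of the traces $\tr_PQ$ over
all $m$-planes $P$. We call a relatively closed subset $Z$ of an open
set $U$ \emph{$m$-minimal} in $U$ if $\tr_mD^2f(y)\le0$ whenever $f$
is $C^2$ and $f|_Z$ has a local maximum at $y$. These are the $(m,0)$
sets of \cite{Wh}, where the following is proved.

\begin{theorem}[White]\label{white}
\begin{enumerate}
\item The support of a stationary $m$-varifold in $U$ is $m$-minimal.
\item If $V_i$ are stationary $m$-varifolds in $U$, then the blow-up set
$$\{y\in U:\ \limsup_i\|V_i\|(B_r(y))=\infty\ \text{for all }r>0\}$$
is $m$-minimal.
\item An $m$-minimal subset of a connected, smooth, properly embedded
$m$-dimensional submanifold $N\subset U$ is either empty or all of $N$.
\end{enumerate}
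\end{theorem}

We will use three elementary consequences of the definition. First, if
$\nabla f(y)\ne0$ at the local maximum, then
\begin{equation}\label{level}
\tr_PD^2f(y)\le0\quad\text{for some $m$-plane }P\perp\nabla f(y).
\end{equation}
To see this, apply the definition to $f+K(f-f(y))^2$ and let
$K\to\infty$. Second, local Hausdorff limits of $m$-minimal sets are
$m$-minimal, since subtracting $|\cdot-y|^4$ makes a maximum strict.
Third, if $\Gamma$ is compact, a bounded set which is $m$-minimal in
$\R^n\setminus\Gamma$ lies in the convex hull of $\Gamma$. This
follows by taking $f=|\cdot-a|^2$ for all $a\in\R^n$.

Throughout, we use coordinates
$(t,s,z)\in\R^{m-1}\times\R\times\R^{n-m}$. The standard half-plane is
$H=\{s\ge0,\ z=0\}$ and its edge is $L=\{s=0,\ z=0\}$. The first
barrier shows that a set close to $H$ is much closer to $H$ near the
edge, provided its boundary is very close to $L$.

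\begin{lemma}\label{wedge}
Let $0<\eps\le\eta\le1/(100m)$. Let $\Gamma\subset T_\eps(L)$ be
relatively closed in $B_1$, and let $Z\subset T_\eta(H)$ be
$m$-minimal in $B_1\setminus\Gamma$. Then every point of
$Z\cap B_{1/4}$ satisfies
$$s\ge-2\eps,\qquad|z|\le2\eps+16m\eta|s|.$$
If $Z\subset T_\eta(L)$, then $Z\cap B_{1/4}\subset T_{2\eps}(L)$.
\end{lemma}

\begin{proof}
Fix $y_0=(t_0,s_0,z_0)\in Z\cap B_{1/4}$ and a unit vector
$e\in\R^{n-m}$. Put $q=m(s^2+|z|^2)-|t-t_0|^2$, so that
$\tr_mD^2q=2$, and let
$$f_1=-s+32\eta q,\qquad f_2=z\cdot e-16m\eta s+32\eta q.$$
On the compact set $(Z\cup\Gamma)\cap\{|t-t_0|\le1/4,\ s\le1/4\}$,
each $f_j$ attains its maximum on $\Gamma$, on $\{|t-t_0|=1/4\}$, or
on $\{s=1/4\}$. On this set $s\ge-\eta$ and $|z|\le\eta$. With
$s_-=\max(-s,0)$, our bound on $\eta$ gives
$$f_j\le\tfrac32\max(s_-,|z|)-32\eta|t-t_0|^2.$$
Hence $f_j\le2\eps$ on $\Gamma$, and $f_j<0$ where $|t-t_0|=1/4$.
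Where $s=1/4$ we have $f_1\le-\frac14+2m\eta+\eta<0$ and
$f_2\le2\eta-2m\eta<0$. Thus $f_j(y_0)\le2\eps$, and the two
inequalities follow because $q(y_0)\ge0$. For the last statement,
apply the first inequality to every half-plane with edge $L$.
\end{proof}

The next lemma replaces the lower density bound at the boundary.

\begin{lemma}\label{thin}
There is an $\eps_0=\eps_0(m)>0$ with the following property. Let
$\Gamma\ni0$ be relatively closed in $B_1$, with
$\beta_\Gamma(x,r)\le\eps_0$ whenever $x\in\Gamma$ and
$B_r(x)\subset B_1$. Let $Z$ be $m$-minimal in $B_1\setminus\Gamma$.
If $Z\cap B_R\subset T_{\eps_0R}(L)$ for some $0<R\le1$, then
$0\notin\overline Z$.
\end{lemma}

\begin{proof}
Call a ball $B_r(x)\subset B_1$ with $x\in\Gamma$ \emph{thin} if
$Z\cap B_r(x)$ lies within $a=16\eps_0r$ of some $(m-1)$-plane $L'$.
We claim that then
\begin{equation}\label{hug}
\dist(y,\Gamma)\le(m+3)a\quad\text{for all }y\in Z\cap B_{r/2}(x).
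\end{equation}
Let $\pi$ be the orthogonal projection onto $L'$. The function
$q=m\dist(\cdot,L')^2-|\pi(\cdot)-\pi(y)|^2$ is nonnegative at $y$. On
$Z\cap\partial B_{(m+3)a}(y)$ it is at most
$(m+4)a^2-(m+3)^2a^2<0$. If \eqref{hug} failed, $q|_Z$ would have a
local maximum, contradicting $\tr_mD^2q=2$.

Let $L''$ realize $\beta_\Gamma(x,r)$. By \eqref{hug},
$Z\cap B_{r/2}(x)\subset T_{(m+4)a}(L'')$. For small $\eps_0$, the
last statement of Lemma~\ref{wedge} applies in $B_{r/2}(x)$ and gives
$Z\cap B_{r/8}(x)\subset T_{2\eps_0r}(L'')$. So $B_{r/8}(x)$ is also
thin.

Suppose $y\in Z\cap B_{R/8}$. Let $x$ be a nearest point of $\Gamma$
and $d=|y-x|>0$. The ball $B_{R/2}(x)$ is thin, and hence so is
$B_r(x)$ for some $r\in(2d,16d]$. Then \eqref{hug} gives
$d\le256(m+3)\eps_0d$, which is false for small $\eps_0$.
\end{proof}

The second barrier is a thin tube of variable radius around a minimal
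submanifold.

\begin{lemma}\label{tube}
Let $N_i$ be embedded minimal $m$-dimensional submanifolds converging
smoothly, with multiplicity one, to $N$ near a point $y_\infty\in N$.
Let $\psi_i>0$ be uniformly bounded functions on $N_i$ converging
smoothly near $y_\infty$ to a function $\psi>0$ with
$$\Delta_N\psi+|A_N|^2\psi<0\quad\text{at }y_\infty.$$
Put $F_i(y)=\inf_{p\in N_i}|y-p|^2/\psi_i(p)^2$, and let
$y_i\to y_\infty$ with $y_i\notin N_i$. Then, for large $i$, $F_i$
does not have a local maximum at $y_i$ on any set which contains $y_i$
and is $m$-minimal near $y_i$.
\end{lemma}

\begin{proof}
Suppose that it does, on a set $Z_i$, along a subsequence. Put
$\tau^2=F_i(y_i)$, so that $0<\tau\to0$, and let
$$G(y)=\tfrac12\min_{p\in N_i}\left(|y-p|^2-\tau^2\psi_i(p)^2\right).$$
Then $G(y_i)=0$, and $G\le0$ on $Z_i$ near $y_i$. For large $i$ and
$y$ near $y_i$, the minimum is attained at a unique and nondegenerate
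point, so $G$ is smooth there. Let $p$ be the minimizer for $y_i$, put
$v=y_i-p$ and $T=T_pN_i$, and drop the index $i$. Writing $\pi_T$ for
the orthogonal projection, we have
$$\nabla G=v,\qquad|v|=\tau\psi,\qquad\pi_Tv=-\tau^2\psi\nabla\psi.$$
The Hessian in $p$ of half the function being minimized is $I-E$, where
$$E=\langle A,v\rangle+\tfrac12\tau^2\nabla^2(\psi^2)=O(\tau).$$
Therefore $D^2G$ is block diagonal. It equals the identity on
$T^\perp$, and on $T$ it equals
$$S=I-(I-E)^{-1}=-E-E^2+O(\tau^3).$$
Since $N_i$ is minimal,
$$\tr S\ge-\tau^2\left(\psi\Delta\psi+|\nabla\psi|^2+|A|^2\psi^2\right)-C\tau^3.$$
Let $P$ be any $m$-plane orthogonal to $v$. As $\dim P=\dim T$,
$$b:=\tr(\pi_P\pi_{T^\perp})=\tr(\pi_{P^\perp}\pi_T)\ge
\frac{|\pi_Tv|^2}{|v|^2}=\tau^2|\nabla\psi|^2.$$
It follows that
$$\tr_PD^2G\ge(1-\|S\|)\,b+\tr S\ge
-\tau^2\psi\left(\Delta\psi+|A|^2\psi\right)-C\tau^3>0$$
for large $i$. This contradicts \eqref{level}.
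\end{proof}

Finally, we record the two properties of $\Sigma_0$ on which parts
(1)--(3) of Theorem~\ref{main} depend.

\begin{lemma}\label{base}
Let $\Sigma_0$ be as in {\rm(A)} or {\rm(B)}.
\begin{enumerate}
\item There is a smooth bounded function $\psi_0\ge1$ on $\R^n$ with
$\Delta_{\Sigma_0}\psi_0+|A_{\Sigma_0}|^2\psi_0<0$ on $\Sigma_0$.
\item Every bounded set $Z$ which is $m$-minimal in
$\R^n\setminus\Gamma_0$ lies in $\Sigma_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation $\Delta\phi+|A|^2\phi=0$ has a solution which is positive
up to the boundary, namely the last component of the upward normal in
case (A) and the constant $1$ in case (B). So the first Dirichlet
eigenvalue of $-\Delta-|A|^2$ is positive. The solution of
$\Delta\psi+|A|^2\psi=-1$ with boundary value $2$ is therefore at
least $2$. Extending it to $\R^n$ proves (1).

For (2), recall that $Z$ lies in the convex hull of $\Gamma_0$. In
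case (B), $Z\setminus\Sigma_0$ is a bounded $m$-minimal subset of
$\R^m\setminus\Sigma_0$, and it is empty by Theorem~\ref{white}(3). In
case (A), let $\Sigma_0$ be the graph of $u$ over $\overline\Omega$.
Let $g$ vanish on $\partial\Omega$ and solve $\mathcal Lg=-1$, where
$\mathcal L$ is the linearized minimal surface operator at $u$. For
small $\tau>0$, the function $u+\tau g$ is a strict supersolution on
$\overline\Omega$. By \eqref{level}, $x_{m+1}-u-\tau g$ cannot have a
positive maximum on $Z\cup\Gamma_0$. Letting $\tau\to0$ shows that $Z$
lies on or below $\Sigma_0$. In the same way it lies on or above
$\Sigma_0$.
\end{proof}

\section{The multiplicity one case}\label{multone}

In this section we prove Theorem~\ref{allard}. Let $x\in\Gamma$, where
$\Gamma$ is relatively closed in $B_r(x)$, and let $V$ be a stationary
integral $m$-varifold in $B_r(x)\setminus\Gamma$ with support
$\Sigma$. We say that $V$ is \emph{$\eta$-flat} in $B_r(x)$ if there
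is an $m$-dimensional half-plane $H'$, with edge $L'\ni x$ and inward
unit conormal $e$, such that
\begin{gather}
\Gamma\cap B_r(x)\subset T_{\eta r}(L'),\qquad
\Sigma\cap B_r(x)\subset T_{\eta r}(H'),\label{flat1}\\
\frac12\le\frac{\|V\|\left(B_{r/8}(x+re/2)\right)}{\omega_m(r/8)^m}\le\frac32.\label{flat2}
\end{gather}
This definition does not bound the mass near $\Gamma$.

\begin{lemma}\label{graph}
Let $V_i$ be $\eta_i$-flat in $B_1$ with respect to $H$, with
boundaries $\Gamma_i$ and $\eta_i\to0$. Then $V_i\to H$ smoothly, with
multiplicity one, on compact subsets of $B_1\setminus L$. Moreover,
$\dist(y,\Gamma_i)\to0$ for every $y\in L\cap B_1$.
\end{lemma}

\begin{proof}
In $B_1\setminus L$, the blow-up set of the $V_i$ is an $m$-minimal
subset of $(H\setminus L)\cap B_1$. By \eqref{flat2} it is a proper
subset, so it is empty by Theorem~\ref{white}. By the compactness and
constancy theorems \cite[Sections 41, 42]{Si}, every subsequential
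limit is an integer multiple of $H$, and \eqref{flat2} shows that the
multiplicity is one. Allard's interior theorem \cite{Al1} gives smooth
convergence.

Suppose that a ball $B\subset B_1$ centered on $L$ misses $\Gamma_i$
along a subsequence. In $B$, the blow-up set of this subsequence lies
in $L$, so it is a proper subset of the $m$-plane containing $H$ and
is again empty. We obtain a stationary limit in $B$, supported in that
plane, with density one on one side of $L$ and zero on the other. This
contradicts the constancy theorem.
\end{proof}

\begin{lemma}\label{improve}
There are $\lambda,\kappa\in(0,1/8)$, depending only on $m$ and $n$,
with the following property. If $V$ is $\eta$-flat in $B_r(x)$, where
$0<\eta\le\kappa$, and $\beta_\Gamma(x,r)\le\kappa\eta$, then $V$ is
$\eta/2$-flat in $B_{\lambda r}(x)$.
\end{lemma}

\begin{proof}
The constants $C,C_0$ below depend only on $m$ and $n$, and $\lambda$
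will be chosen in terms of them. If no $\kappa$ works, then after
scaling there are counterexamples $V_i$ which are $\eta_i$-flat in
$B_1$ with respect to $H$, where $\eta_i\to0$, and
$$\Gamma_i\cap B_1\subset T_{\eps_i}(L_i),\qquad\eps_i=\eta_i/i,$$
for some $(m-1)$-planes $L_i$ through $0$.

Let $e_1,\dots,e_{m-1}$ be an orthonormal basis of $L$. By
Lemma~\ref{graph}, $\Gamma_i$ contains points converging to each
$e_j/2$. These points lie within $\eta_i$ of both $L$ and $L_i$. So
there is a rotation within $C\eta_i$ of the identity which takes $L_i$
to $L$. After applying it we have, in $B_1$,
$$\Gamma_i\subset T_{\eps_i}(L),\qquad\Sigma_i\subset T_{C_0\eta_i}(H),$$
and $V_i$ still converges smoothly to $H$ away from $L$.

Write $\Sigma_i$ as the graph of $u_i$ over larger and larger compact
subsets of $(H\setminus L)\cap B_1$. By interior estimates for the
minimal surface system, a subsequence of $u_i/\eta_i$ converges
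smoothly to a harmonic map $u$ with $|u|\le C_0$. Lemma~\ref{wedge}
gives
\begin{equation}\label{edgebound}
s\ge-2\eps_i,\qquad|z|\le2\eps_i+C\eta_i|s|\qquad\text{on }\Sigma_i\cap B_{1/4}.
\end{equation}
In particular $|u|\le Cs$ in $B_{1/4}$, so $u$ extends harmonically
across $L$ by odd reflection. Hence there is an $a\in\R^{n-m}$ with
$|a|\le C$ and
$$|u(t,s)-sa|\le C(|t|^2+s^2)\quad\text{in }B_{1/8}.$$

Let $H_i=\{(t,s,\eta_isa):s\ge0\}$, a half-plane with edge $L$. For
large $i$, every point of $\Sigma_i\cap B_\lambda$ lies within
$C\lambda^2\eta_i$ of $H_i$. For points with $s\ge\lambda^2$ this
follows from the convergence to $u$, and for the others it follows
from \eqref{edgebound}. Choose $\lambda$ with $C\lambda\le1/2$. Then,
for large $i$, \eqref{flat1} holds in $B_\lambda$ with $H_i$ and
$\eta_i/2$. Smooth convergence gives \eqref{flat2} as well. So $V_i$
is not a counterexample.
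\end{proof}

\begin{proposition}\label{propagate}
For every $\eta>0$ there is an $\eps=\eps(m,n,\eta)>0$ with the
following property. If $V$ is $\eps$-flat in $B_R(x)$ and
$\beta_\Gamma(x,r)\le\eps$ for all $r\le R$, then $V$ is $\eta$-flat
in $B_r(x)$ for all $r\le R$.
\end{proposition}

\begin{proof}
Take $\eta'\le\min(\kappa,\lambda\eta)$ and $\eps=\kappa\eta'$. By
Lemma~\ref{improve} and induction, $V$ is $\eta'$-flat in
$B_{\lambda^kR}(x)$ for every $k\ge0$. For
$\lambda^{k+1}R\le r\le\lambda^kR$, the same half-plane satisfies
\eqref{flat1} in $B_r(x)$ with $\eta'/\lambda\le\eta$. It also
satisfies \eqref{flat2} if $\eta'$ is small, by Lemma~\ref{graph}.
\end{proof}

To describe $\Sigma$ near $\Gamma$ we need a smooth substitute for
$d=\dist(\cdot,\Gamma)$, and we use the construction of Lieberman
\cite{Li}. Fix a smooth radial probability density $\varphi$ supported
in $B_1$. The function
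$$D(y,\tau)=\int d(y+\tau w/2)\,\varphi(w)\,dw$$
is smooth for $\tau>0$ and satisfies $|\partial_\tau D|\le1/2$. So the
equation $\tau=D(y,\tau)$ has a unique solution $\tau(y)$. It is
smooth off $\Gamma$ and lies between $2d/3$ and $2d$. When $\Gamma=L$,
symmetry gives $\tau=cd$ for a constant $c\in[2/3,2]$. For general
$\Gamma$ we put $\rho=\tau/c$, so that
\begin{equation}\label{rho}
d/3\le\rho\le3d.
\end{equation}
The construction commutes with similarities. If sets $\Gamma_i$
converge locally in the Hausdorff sense, then the functions $\rho_i$
converge smoothly away from the limit set.

We call a point $y\notin\Gamma$ an \emph{$\eta$-edge point} if, for
some nearest point $x\in\Gamma$, $V$ is $\eta$-flat in $B_r(x)$ for
all $r\le d(y)/\eta$. Suppose that $y_i$ is an $\eta_i$-edge point for
$V_i$, where $\eta_i\to0$. Normalize so that $x_i=0$ and $|y_i|=1$.
Applying Lemma~\ref{graph} in $B_1,B_2,\dots$, we find, after passing
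to a subsequence and rotating, that
\begin{equation}\label{blowup}
\begin{gathered}
\Gamma_i\to L,\qquad y_i\to y_\infty\ \text{with }\dist(y_\infty,L)=1,\\
V_i\to H\ \text{ and }\ \rho_i\to\dist(\cdot,L)\quad\text{smoothly in }\R^n\setminus L.
\end{gathered}
\end{equation}

\begin{lemma}\label{collar}
There is an $\eta_1=\eta_1(m,n)>0$ with the following property. Near
each $\eta_1$-edge point of $\Sigma$, the varifold $V$ is smooth with
multiplicity one, and $X=\nabla^\Sigma\rho/|\nabla^\Sigma\rho|^2$ is
defined and satisfies $|X|\le2$. Let $c_1,c_2:(0,t_0]\to\Sigma$ be
distinct integral curves of $X$ with $\rho(c_j(t))=t$, consisting of
$\eta_1$-edge points. Then $c_1(t)$ and $c_2(t)$ converge to distinct
points of $\Gamma$ as $t\to0$.
\end{lemma}

\begin{proof}
In the limit \eqref{blowup}, $X$ becomes the constant unit field
$\partial_s$. So, if $\eta_1$ is small and $p\in\Sigma$ is an
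$\eta_1$-edge point, the first assertion holds, and also
$$|X(p)-X(p')|\le\frac{|p-p'|}{2\rho(p)}$$
for all $p'\in\Sigma$ with $\rho(p')=\rho(p)$ and
$|p-p'|\le10\rho(p)$.

The curves $c_j$ have speed at most $2$, so they have limits, which
lie in $\Gamma$ by \eqref{rho}. Put $\ell(t)=|c_1(t)-c_2(t)|>0$. If
$\ell(t)\le10t$ for all $t$, then $\ell'\le\ell/(2t)$. This gives
$\ell(t)\ge\ell(t_0)\sqrt{t/t_0}$, which exceeds $10t$ for small $t$.
So $\ell(t)>10t$ for some $t$, and the two limits are at least $6t$
apart.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{allard}]
Consider any sequence $V_i,\Gamma_i$ satisfying the hypotheses with
$\eps_i\to0$. It suffices to prove the conclusion for infinitely many
$i$. After rotating, $\Gamma_i\subset T_{\eps_i}(L)$. A subsequence of
$V_i$ converges in $B_1\setminus L$ to a stationary integral varifold
$W$ of mass at most $\omega_m/2$. By the interior monotonicity
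formula, the supports converge as well.

If $W$ vanished in some ball $B_{2R}$, then $\Sigma_i\cap B_R$ would
lie in $T_{\eps_0R}(L)$ for large $i$. By Lemma~\ref{thin}, this
contradicts $0\in\overline{\Sigma_i}$. So $W$ has mass in every ball
about $0$.

Let $\vartheta(t,s,z)=(t,-s,-z)$. By the reflection principle
\cite[3.2]{Al2}, if $W$ has finite mass, has no mass on $L$, and is
stationary off $L$, then $W+\vartheta_\#W$ is stationary across $L$.
In our case this sum is integral, has $0$ in its support, and has mass
at most $\omega_m$ in $B_1$. By monotonicity it is a cone of density
one, and hence a plane $P$. By the constancy theorem, $W$ has
multiplicity $0$ or $1$ on each component of $P\setminus L$, and
$\vartheta$ exchanges the two values. So $P\setminus L$ is
disconnected, $L\subset P$, and $W$ is a half-plane with edge $L$ and
multiplicity one.

It follows that $V_i$ is $o(1)$-flat in $B_{1/2}(x)$, uniformly for
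$x\in\Gamma_i\cap B_{1/4}$. By Proposition~\ref{propagate}, there are
$\eta_i\to0$ such that $V_i$ is $\eta_i$-flat in $B_r(x)$ for all such
$x$ and all $r\le1/2$.

Let $p\in\Sigma_i\cap B_{1/16}$, and let $x$ be a nearest point of
$\Gamma_i$. We apply Lemma~\ref{graph} after rescaling $B_{2d(p)}(x)$
to $B_1$. By its second assertion, $p$ stays away from the edge. By
its first assertion, for large $i$ the varifold $V_i$ is smooth with
multiplicity one near every such $p$, and $d(p)|A(p)|\le\eta$.

It remains to find charts along the boundary. Fix a large $i$, drop
the index, and let $x\in\Gamma\cap B_{1/16}$. Choose $t_0$ so small
that all points of $\Sigma\cap B_{20t_0}(x)$ are $\eta_1$-edge points.
In this ball, $N=\Sigma\cap\{\rho=t_0\}$ is a smooth
$(m-1)$-manifold. Let $\Psi(p,t)$ be the point with $\rho=t$ on the
integral curve of $X$ through $p\in N$, and let $\Psi(p,0)$ be its
limit. Since $|X|\le2$, the map
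$$\Psi:\left(N\cap\overline{B_{10t_0}(x)}\right)\times[0,t_0]\to\Sigma\cup\Gamma$$
is well defined and continuous. It is injective by Lemma~\ref{collar},
so it is an embedding. Every point of $\Sigma\cap B_{t_0/3}(x)$ has
$\rho<t_0$ and flows to $N\cap B_{3t_0}(x)$, so it lies in the image.
By \eqref{flat2}, every point of $\Gamma\cap B_{t_0/3}(x)$ is a limit
of such points, so it too lies in the image. Thus $\Psi^{-1}$ maps
$(\Sigma\cup\Gamma)\cap B_{t_0/3}(x)$ homeomorphically onto an open
subset of $N\times[0,t_0)$, and $\Gamma$ corresponds to $t=0$.
\end{proof}

\section{The general case}\label{general}

We now prove Theorem~\ref{main}. We will construct one solution of
multiplicity one and compare all other solutions with it. Near the
boundary, the comparison uses the function
\begin{equation}\label{F}
F(y)=\inf_{p\in\Sigma}\frac{|y-p|^2}{\rho(p)}.
\end{equation}

\begin{lemma}\label{parabola}
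There is an $\eta_2=\eta_2(m,n)>0$ such that the following holds at
every $\eta_2$-edge point $y$.
\begin{enumerate}
\item $F(y)\le5d(y)$, and the infimum is attained at a point $p$ with
$\rho(p)\le60d(y)$.
\item If $y\notin\Sigma$, then $F$ does not have a local maximum at
$y$ on any set which contains $y$ and is $m$-minimal near $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove (1) and (2) for large $i$ in the situation
\eqref{blowup}. We first compute the limiting function. Let
$y=(t,s,z)$ and $\varrho=(s^2+|z|^2)^{1/2}>0$. For $p=(t',s',0)$ with
$s'>0$,
$$\frac{|y-p|^2}{s'}=\frac{|t-t'|^2+\varrho^2}{s'}+s'-2s.$$
This has a unique minimum, which is nondegenerate, at $t'=t$ and
$s'=\varrho$. Its value is
$$F_\infty(y)=2(\varrho-s).$$
Since $F_\infty(y_\infty)\le4$, we have $F_i\le5$ on a fixed
neighborhood of $y_\infty$ for large $i$. If
$|y_i-p|^2\le6\rho_i(p)$, then \eqref{rho} gives
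$(d_i(p)-1)^2\le18d_i(p)$. Hence $1/20\le d_i(p)\le20$ and
$|y_i-p|\le19$. This proves (1).

In the same way, for all $y$ near $y_\infty$ the minimizers lie in a
fixed compact subset of $\R^n\setminus L$, on which $\Sigma_i$ and
$\rho_i$ converge smoothly. By nondegeneracy, $F_i$ is smooth near
$y_\infty$ and converges smoothly to $F_\infty$.

Suppose first that $y_\infty\notin H$. The Hessian of $F_\infty$ at
$y_\infty$ is nonnegative, and its kernel is the $m$-plane spanned by
$L$ and $\nabla\varrho$. This plane is not orthogonal to
$\nabla F_\infty$, because
$\nabla F_\infty\cdot\nabla\varrho=2(1-s/\varrho)>0$. So
$\tr_PD^2F_\infty>0$ for every $m$-plane $P\perp\nabla F_\infty$. The
same is then true of $F_i$ at $y_i$, and (2) follows from
\eqref{level}.

If $y_\infty\in H$, the minimizers converge to $y_\infty$. In this
case (2) follows from Lemma~\ref{tube}, applied to the part of
$\Sigma_i$ near $y_\infty$ with $\psi_i=\sqrt{\rho_i}$, since $H$ is
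flat and $\Delta\sqrt s<0$.
\end{proof}

Next we construct a solution. Since $\Gamma$ may have infinite
$(m-1)$-dimensional measure, we approximate it by cubical cycles. We
use flat chains modulo $2$, for which we refer to \cite{Fl}.

\begin{lemma}\label{exist}
There is an $\eps_1=\eps_1(m,n)>0$ with the following property. Let
$\gamma_i:\Gamma_0\to\R^n$ be continuous with
$|\gamma_i(x)-x|\le\delta_i\to0$, and suppose that each
$\Gamma_i=\gamma_i(\Gamma_0)$ is $(\eps_1,r_0)$-straight. Then, along
a subsequence, there are stationary integral varifolds $V_i$ in
$\R^n\setminus\Gamma_i$ which converge smoothly to $\Sigma_0$, with
multiplicity one, away from $\Gamma_0$. Their supports converge to
$\Sigma_0$ in the Hausdorff metric.
\end{lemma}

\begin{proof}
Fix a large $i$ and drop the index. For $x\in\Gamma$ and $r\le r_0$,
the set $\Gamma\cap B_r(x)$ can be covered by $C(m)\eps_1^{1-m}$ balls
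of radius $4\eps_1r$ centered on $\Gamma$. Choose $\eps_1<1/4$ so that
this number is at most $(4\eps_1)^{1/2-m}$. From now on $C$ may depend
on $\Sigma_0$, but not on $i$. Since
$\Gamma\subset T_\delta(\Gamma_0)$, we can cover $\Gamma$ by
$C\delta^{1-m}$ balls of radius $\delta$ centered on $\Gamma$.

Let $Y_k$ be the union of the closed cubes of the grid of side
$2^{-k}\delta$ which meet $\Gamma$. Iterating the covering estimate,
we see that $Y_k$ consists of at most $C\delta^{1-m}2^{k(m-1/2)}$
cubes. Let $P_k$ be a cubical cycle representing
$\gamma_*[\Gamma_0]\in H_{m-1}(Y_k;\mathbb Z_2)$. Since
$Y_{k+1}\subset Y_k$, the cycle $P_k+P_{k+1}$ bounds a cubical chain
in $Y_k$ with cells of side $2^{-k-1}\delta$. Each cell occurs at most
once, so this chain has mass at most $C\delta2^{-k/2}$.

The cycle $P_0$ has mass at most $C$ and lies in
$T_{C\delta}(\Gamma_0)$. Let $\pi$ be the nearest point projection
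onto $\Gamma_0$. Since $\pi\circ\gamma$ is homotopic to the identity,
$\pi_\#P_0=\Gamma_0$. The straight homotopy shows that $P_0+\Gamma_0$
bounds a chain of mass at most $C\delta$. Summing, we find that
$P_k+\Gamma_0$ bounds a chain of mass at most $C\delta$ for every $k$.

Let $S_k$ be a chain of least mass with boundary $P_k$. It lies in the
convex hull of $P_k$, it has mass at most
$\mathcal H^m(\Sigma_0)+C\delta$, and its varifold is stationary off
$P_k$. As $k\to\infty$ along a subsequence, the chains converge to a
flat chain $S$, and the varifolds converge in $\R^n\setminus\Gamma$ to
a stationary integral varifold $V$ with the same mass bound. Off
$\Gamma$, the mass measure of $S$ is at most $\|V\|$. The flat
distance from $\partial S$ to $\Gamma_0$ is at most $C\delta$.

Now let $i\to\infty$ and pass to limits $S_\infty$ and $V_\infty$. By
Lemma~\ref{base}(2), the supports of the $V_i$ accumulate only on
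$\Sigma_0$. So $V_\infty$ is an integer multiple of $\Sigma_0$, and
the mass bound shows that the multiplicity is at most one. The chain
$S_\infty$ has finite mass, so it is rectifiable, and it is nonzero
because $\partial S_\infty=\Gamma_0$. It therefore has positive mass
off $\Gamma_0$, and the multiplicity is exactly one. Allard's interior
theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\eta=\min(\eta_1,\eta_2,1/2)$, and let $\eps\le\min(\eps_1,\eta)$
be as in Proposition~\ref{propagate}. This number depends only on $m$
and $n$. Consider any sequence $\gamma_i$ as in the theorem with
$\delta_i\to0$. It suffices to prove the conclusions for infinitely
many $i$. Let $V_i$ be given by Lemma~\ref{exist}, and let $\Sigma_i$
be its support in $\R^n\setminus\Gamma_i$.

\medskip
\noindent\emph{Step 1: the structure of $\Sigma_i$.}
Choose $r_1\le r_0$ so small that, for all $x\in\Gamma_0$ and
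$r\le2r_1$, the surface $\Sigma_0$ is $\eps/4$-flat in $B_r(x)$ with
respect to its tangent half-plane, with the ratio in \eqref{flat2}
lying in $[3/4,5/4]$. For large $i$, $V_i$ is then $\eps$-flat in
$B_{r_1}(x)$ for every $x\in\Gamma_i$. By
Proposition~\ref{propagate}, it is $\eta$-flat in all smaller
concentric balls. Hence every $y$ with
$$0<d_i(y)\le r_2:=\eta r_1$$
is an $\eta$-edge point. By Lemmas~\ref{collar} and~\ref{exist},
$\Sigma_i$ is smooth and embedded, and it satisfies (2). By
\eqref{flat2}, its closure is $\Sigma_i\cup\Gamma_i$.

Put $t_0=r_2/4$. As in the proof of Theorem~\ref{allard}, the flow of
$X$ gives a homeomorphism
$$\left(\Sigma_i\cap\{\rho_i=t_0\}\right)\times[0,t_0]\to
\overline{\Sigma_i}\cap\{\rho_i\le t_0\}$$
under which $t=0$ corresponds to $\Gamma_i$. Thus
$\overline{\Sigma_i}$ is the compact manifold
$\Sigma_i\cap\{\rho_i\ge t_0\}$ with a collar attached. The same holds
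for $\Sigma_0$ and the function $\rho_0$ associated with $\Gamma_0$,
and $t_0$ is a regular value of $\rho_0$ on $\Sigma_0$. By smooth
convergence, $\Sigma_i\cap\{\rho_i\ge t_0\}$ is diffeomorphic to
$\Sigma_0\cap\{\rho_0\ge t_0\}$ for large $i$. This proves (1).

\medskip
\noindent\emph{Step 2: uniqueness.}
We claim that, for large $i$, every bounded set which is $m$-minimal
in $\R^n\setminus\Gamma_i$ lies in $\Sigma_i$. Suppose instead that,
along a subsequence, $Z_i$ is such a set and
$Z_i\not\subset\Sigma_i$. Each $Z_i$ lies in the convex hull of
$\Gamma_i$, and by Lemma~\ref{base}(2) the $Z_i$ accumulate only on
$\Sigma_0$. Therefore
\begin{equation}\label{close}
\sup_{y\in Z_i}\dist(y,\Sigma_i)\to0.
\end{equation}

Let $F_i$ be given by \eqref{F}, extended by zero on $\Gamma_i$. Take
$\psi_0$ from Lemma~\ref{base}, put $K=\sup\psi_0^2$ and
$\mu=r_2/(6K)$, and let
$$G_i(y)=\min_{p\in\overline{\Sigma_i}}\frac{|y-p|^2}{\mu\,\psi_0(p)^2}.$$
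The function $G_i$ is continuous. The function $F_i$ is an infimum of
continuous functions off $\Gamma_i$, and it tends to zero at
$\Gamma_i$ by Lemma~\ref{parabola}(1), so it is upper semicontinuous.
Both vanish on $\overline{\Sigma_i}$, and $G_i>0$ elsewhere. So
$\max(F_i,G_i)$ attains a positive maximum on $Z_i\cup\Gamma_i$, at a
point $y_i\in Z_i\setminus\overline{\Sigma_i}$. There are two cases.
\begin{itemize}
\item Suppose $F_i(y_i)>G_i(y_i)$. Then $F_i|_{Z_i}$ has a maximum at
$y_i$, so $d_i(y_i)>r_2$ by Lemma~\ref{parabola}(2). Let $p$ be a
minimizer for $G_i(y_i)$. Then
$|y_i-p|\le\sqrt K\dist(y_i,\Sigma_i)$, so \eqref{close} gives
$d_i(p)\ge r_2/2$ for large $i$. Hence
$\rho_i(p)\ge r_2/6\ge\mu\psi_0(p)^2$. This gives
$F_i(y_i)\le G_i(y_i)$, a contradiction.
\item Suppose $G_i(y_i)\ge F_i(y_i)$. Then $G_i|_{Z_i}$ has a maximum
at $y_i$. If $d_i(y_i)<\mu/60$, then by Lemma~\ref{parabola}(1) the
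infimum $F_i(y_i)$ is attained at a point $p$ with
$\rho_i(p)<\mu\le\mu\psi_0(p)^2$. This would give
$G_i(y_i)<F_i(y_i)$. So $d_i(y_i)\ge\mu/60$. If this case occurs for
infinitely many $i$, a subsequence of $y_i$ converges to an interior
point of $\Sigma_0$. This contradicts Lemma~\ref{tube}, applied with
$\psi_i=\sqrt\mu\,\psi_0|_{\Sigma_i}$.
\end{itemize}
This proves the claim. By Theorem~\ref{white}(1), any varifold as in
(3) is supported in the connected submanifold $\Sigma_i$. The
constancy theorem \cite[Section 41]{Si} now gives (3).

\medskip
\noindent\emph{Step 3: branched surfaces.}
Let $m=2$, fix a large $i$ and drop the index. By (1),
$\overline\Sigma$ is a closed disk. Let $S$ be a compact connected
surface, and let $f:S\to\R^n$ be continuous, a branched minimal
immersion in the interior, and a homeomorphism from $\partial S$ onto
$\Gamma$. The set $f(S)\setminus\Gamma$ is the support of a stationary
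varifold, so $f(S)\subset\overline\Sigma$.

No interior point of $S$ is mapped to a point $x\in\Gamma$. Otherwise
the dilations of $f(S)$ about $x$ would accumulate on a whole plane,
contradicting \eqref{flat1} with $\eta\le1/2$. So $f$ is a proper,
weakly conformal map from the interior of $S$ to $\Sigma$, and hence a
branched covering. Orient $S$ by pulling back an orientation of
$\Sigma$. The number of sheets is the degree of
$f:(S,\partial S)\to(\overline\Sigma,\Gamma)$. This equals the degree
on the boundary, which is one. Thus $f$ has no branch points and is a
homeomorphism onto $\overline\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{quasi}]
We use the following standard fact; see \cite{Va} for the compactness
theory, the limit being identified by Liouville's theorem. Let
$\Phi_i$ be $K_i$-quasiconformal maps of $\R^n$ with $K_i\to1$,
$\Phi_i(0)=0$ and $\max_{|y|=1}|\Phi_i(y)|=1$. Then a subsequence
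converges locally uniformly, together with the inverses, to an
orthogonal map.

Let $\Sigma_0$ be the closed unit ball of $\R^m$, and take $r_0=\eps$
in Theorem~\ref{main}. Suppose that the corollary fails for maps
$\Phi_i$ with $K_i\to1$. After composing with similarities and passing
to a subsequence, $\Phi_i$ converges to the identity. It suffices to
show that $\Gamma_i=\Phi_i(S^{m-1})$ is $(\eps,r_0)$-straight for
large $i$.

Let $x_i=\Phi_i(a_i)\in\Gamma_i$ and $r_i\le r_0$. Choose $t_i$ with
$\max_{|y|=1}|\Phi_i(a_i+t_iy)-x_i|=r_i$, and note that
$\limsup t_i\le r_0$. Apply the fact above to the maps
$y\mapsto(\Phi_i(a_i+t_iy)-x_i)/r_i$. It shows that every
subsequential limit of $(\Gamma_i-x_i)/r_i$ is an $(m-1)$-plane or an
$(m-1)$-sphere of radius at least $1/r_0$, passing through $0$. Hence
$\limsup\beta_{\Gamma_i}(x_i,r_i)\le r_0/2<\eps$, as required.
\end{proof}

\end{document}
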